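\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Sharp estimates for the complex Monge-Amp\`ere equation]{Sharp estimates for the complex Monge-Amp\`ere equation with continuous or bounded right hand side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\omega_\varphi^n=e^F\omega_0^n$ on a compact K\"ahler manifold. For continuous $F$ we estimate $\varphi$ in $W^{2,p}$ for every $p<\infty$, and for Dini continuous $F$ we bound the complex Hessian. For bounded $F$ we estimate $\varphi$ in $W^{2,1+\eta}\cap C^{2/n+\eta}$ and, when $n\ge3$, its gradient in $L^{\frac{2(n-1)}{n-2}+\eta}$. These three thresholds are sharp on every compact K\"ahler manifold. In particular, the $C^{1,\alpha}$ estimate for bounded $F$ conjectured by Chen and Cheng holds on surfaces and fails in all higher dimensions.
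\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega_0)$ be a connected compact K\"ahler manifold of complex dimension $n\ge2$. Calabi asked whether every volume form of the right total mass comes from a K\"ahler metric in $[\omega_0]$. With $dd^c=\sqrt{-1}\partial\bar\partial$ and $\omega_\varphi=\omega_0+dd^c\varphi$, this amounts to solving
\begin{equation}\label{MA}
\omega_\varphi^n=e^F\omega_0^n,\qquad \omega_\varphi>0,\qquad \sup_M\varphi=0,
\end{equation}
and Yau \cite{Yau} did so for smooth $F$. For less regular $F$, the results closest to ours are the following.

\begin{enumerate}
\item Ko\l odziej \cite{Ko} bounded $\varphi$ when $e^F\in L^p$, $p>1$. Hu and Zhou \cite{HuZhou}, improving on \cite{DDGHKZ}, obtained a $C^\alpha$ estimate for all $\alpha<\frac{2(p-1)}{np}$. For bounded $F$ this covers every $\alpha<2/n$.
\item Chen and Cheng \cite{CC} bounded $\nabla\varphi$ in every $L^p$, $p<\infty$, when $F$ is continuous, or when $n=2$ and $F$ is bounded. They bounded $\nabla\varphi$ in $L^\infty$ when the modulus of continuity $\mu$ of $F$ satisfies $\int_0^1\mu(r)^2r^{-1}dr<\infty$. Their Conjecture 1.1 asks for a $C^{1,\alpha}$ estimate when $F$ is bounded, and for a $C^{2,\alpha}$ estimate when $F\in C^\alpha$.
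\item Li, Wang and Zheng \cite{LWZ} proved the second half of that conjecture. Their theorem has been extended to the Dirichlet problem \cite{HuangZhang} and to Hessian equations on Hermitian manifolds \cite{JLZ}. In all of these works $F$ is H\"older continuous.
\end{enumerate}

This paper treats right hand sides below the H\"older class. Let $\mu(r)=\sup_{d(x,y)\le r}|F(x)-F(y)|$, where $d$ is the distance of $\omega_0$. For $1<a<2$ we write $C^a$ for $C^{1,a-1}$. All constants may depend on $(M,\omega_0)$.

\begin{thm}\label{main}
Let $\varphi$ be a smooth solution of \eqref{MA} with $\|F\|_\infty\le L$.
\begin{itemize}
\item[(i)] For every $p<\infty$ we have $\|\varphi\|_{W^{2,p}}\le C$, where $C$ depends only on $p$, $L$ and a modulus of continuity of $F$. In particular $\varphi$ is bounded in $C^{1,\alpha}$ for every $\alpha<1$.
\item[(ii)] There are $\eta>0$ and $C$, depending only on $L$, such that
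\[
\|\varphi\|_{W^{2,1+\eta}}+\|\varphi\|_{C^{2/n+\eta}}\le C .
\]
For $n=2$ this includes a $C^{1,\eta}$ estimate. For $n\ge3$ we also have $\|\nabla\varphi\|_{L^q}\le C$ with $q=\frac{2(n-1)}{n-2}+\eta$.
\item[(iii)] If $\int_0^1\mu(r)r^{-1}dr\le I$, then $C^{-1}\omega_0\le\omega_\varphi\le C\omega_0$, where $C$ depends only on $L$ and $I$.
\end{itemize}
\end{thm}

Part (i) gives the pointwise gradient bound of \cite{CC} with no integral condition on $\mu$, and gains a full derivative over the $L^p$ bound there. Part (iii) weakens the hypothesis of the known Laplacian estimate from H\"older to Dini continuity. The exponents in (ii) are the best possible in the following sense.

\begin{thm}\label{sharp}
Let $(M,\omega_0)$ be any compact K\"ahler manifold of dimension $n\ge2$. Let $p>1$, $2/n<a<2$ and, if $n\ge3$, $q>\frac{2(n-1)}{n-2}$. There are smooth solutions $(\varphi_k,F_k)$ of \eqref{MA} with $\sup_k\|F_k\|_\infty<\infty$ for which $\|\Delta\varphi_k\|_{L^p}$, $\|\varphi_k\|_{C^a}$ and, if $n\ge3$, $\|\nabla\varphi_k\|_{L^q}$ all tend to infinity.
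\end{thm}

The two theorems decide the remaining half of the conjecture.

\begin{cor}
For $n=2$, a bound on $\|F\|_\infty$ gives a $C^{1,\alpha}$ bound on $\varphi$, with an exponent $\alpha>0$ that necessarily depends on the bound. For $n\ge3$, a bound on $\|F\|_\infty$ does not in general give even a Lipschitz bound.
\end{cor}

\begin{rem}
We state a priori estimates. They pass to the continuous weak solution with nonsmooth $F$ by mollifying $F$, renormalizing, and using the stability theorem of \cite{Ko2}. We do not determine the optimal dependence of $\eta$ on $L$.
\end{rem}

For strictly convex solutions of the real Monge-Amp\`ere equation, the $W^{2,p}$ and $C^{1,\alpha}$ estimates are due to Caffarelli \cite{Ca1,Ca2}, the $W^{2,1+\eta}$ estimate to De Philippis, Figalli and Savin \cite{DFS} and Schmidt \cite{Sch}, and the counterexamples to X.-J. Wang \cite{XJW}. In the complex case, Cheng and Xu \cite{CX} proved $W^{2,p}$ estimates for small perturbations of a smooth solution. The smallness they require depends on that solution, so their theorem does not cover a general continuous $F$.

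Let us describe the proofs. For the Hessian estimates we run the parabolic Monge-Amp\`ere flow from $\varphi$. The use of a flow for this problem comes from \cite{LWZ}, and a comparison of the trace at earlier and later times appears in \cite{JLZ}. The integration by parts goes back to Chen and He \cite{CH}. The splitting of $F$ into a smooth part and a small part, at a scale depending on $p$, is taken from \cite{CC}. The new ingredient is a weight, depending on the speed of the flow, which makes the weighted $L^p$ norm of the trace almost \emph{increasing} in time. The initial trace is then controlled by the smoothed one. This is done in Sections 2 and 3.

The exponent $2/n$ is critical for the maximum principle, and Section 4 passes it by a different argument. We average Kiselman's transform \cite{Ki} of $\varphi$ over about $1/\eps$ consecutive scales. Each scale contributes equally to $n-1$ eigenvalues of a barrier, so the determinant gains a factor $\eps^{1-n}$. Kiselman's transform is a standard tool for H\"older estimates \cite{De,DDGHKZ}, and \cite{HuZhou} reports that McCleerey has announced a proof of their estimate by a two-point maximum principle. Section 5 proves Theorem \ref{sharp} by a self-similar construction. Compactness of $M$ is essential throughout, since the Pogorelov type solutions in \cite{He} rule out interior versions of Theorem \ref{main}.

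\section{Estimate of the Hessian in $L^p$}

We write $\Delta=\tr_{\omega_0}dd^c$ and $\Delta_\psi=\tr_{\omega_\psi}dd^c$. The real parts of the Hermitian pairings of gradients are $\langle\cdot,\cdot\rangle_0$ and $\langle\cdot,\cdot\rangle_\psi$. We assume $L\ge1$. Unless stated otherwise, $c,C>0$ depend only on $(M,\omega_0)$ and $L$. By \cite{Yau,Ko}, $\|\varphi\|_\infty\le C$. The aim of this section is the following quantitative statement.

\begin{thm}\label{quant}
Let $\varphi$ be a smooth solution of \eqref{MA} and let $G$ be smooth. Suppose that $\|F\|_\infty,\|G\|_\infty\le L$ and $\|F-G\|_\infty\le\eps$, where $0<\eps\le2L$. Let $K\ge1+\|\nabla G\|_\infty^2+\|\Delta G\|_\infty$. If
\begin{equation}\label{range}
1<p\le p(\eps):=1+\frac{e^{-\eps^2}}{11\,\eps},
\end{equation}
then $\|\varphi\|_{W^{2,p}}\le C_pK^{n-1}$, where $C_p$ depends only on $(M,\omega_0)$, $L$ and $p$.
\end{thm}

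The range \eqref{range} does not depend on $G$, on the manifold, or on the dimension.

\subsection{The flow}
By Cao's theorem \cite{Cao}, the problem
\begin{equation}\label{flow}
\partial_t\psi=\log\frac{\omega_\psi^n}{\omega_0^n}-G,\qquad\psi(0)=\varphi
\end{equation}
has a smooth solution for all $t\ge0$. We use it for $0\le t\le1/K$. Put
\[
f=\partial_t\psi,\qquad h=\tr_{\omega_0}\omega_\psi,\qquad d\nu=e^G\omega_0^n=e^{-f}\omega_\psi^n .
\]
Since $\partial_tf=\Delta_\psi f$, we have $|f|\le\eps$. Hence $|\psi-\varphi|\le\eps t$, and $h\ge c$ by the arithmetic-geometric mean inequality. Also $\partial_th=\Delta f$, and $|\nabla a|_0^2\le h|\nabla a|_\psi^2$ for every function $a$.

The Aubin--Yau inequality (see \cite{Yau}, or \cite[Section 3]{LWZ} for this form) states that
\[
\Delta_\psi\log h\ge\frac{\Delta(f+G)}h-(A-1)\tr_{\omega_\psi}\omega_0
\]
for a constant $A$ depending only on $\omega_0$. Therefore $w=\log h-A\psi$ satisfies
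\begin{equation}\label{w}
\partial_tw=\frac{\Delta f}h-Af,\qquad(\partial_t-\Delta_\psi)w\le-\tr_{\omega_\psi}\omega_0+CK .
\end{equation}
The next lemma is a form of the smoothing estimate used in \cite{HuZhou}.

\begin{lem}\label{smooth}
For $0<t\le1/K$ we have $h\le Ct^{1-n}$.
\end{lem}

\begin{proof}
The function $w+(n-1)\log t$ attains its maximum on $M\times(0,1/K]$. At that point \eqref{w} gives $\tr_{\omega_\psi}\omega_0\le CK+(n-1)/t\le C/t$, so $h\le e^{f+G}(\tr_{\omega_\psi}\omega_0)^{n-1}\le Ct^{1-n}$ there. Since $\psi$ is bounded, the lemma follows.
\end{proof}

\subsection{A backward monotonicity formula}
Define
\[
\lambda=1+\eps^{-2},\qquad b=b(f)=\tfrac12\exp\big(\lambda(f^2-\eps^2)\big),
\]
so that $\frac12e^{-1-\eps^2}\le b\le\frac12$. For $p>1$ put
\[
\zeta=e^{pw},\qquad X=p\nabla w,\qquad Y=\nabla f,\qquad Z=X+(2\lambda f-\tfrac12)Y .
\]

\begin{lem}\label{mono}
For every $p>1$,
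\begin{equation}\label{forward}
\frac d{dt}\int_M\zeta b\,d\nu\le CpK\int_M\zeta\,d\nu-\int_M\zeta b\Big(|Z|_\psi^2+(2\lambda-\tfrac14)|Y|_\psi^2\Big)d\nu .
\end{equation}
If $p\le p(\eps)$, then $J=\int_M\zeta(1-b)\,d\nu$ satisfies
\begin{equation}\label{backward}
\frac{dJ}{dt}\ge-Cp^2\int_M\zeta\Big(K+\frac{|\nabla\psi|_0^2}h\Big)d\nu .
\end{equation}
The constant $C$ is independent of $p$, $\eps$ and $K$.
\end{lem}

\begin{proof}
By the inequality in \eqref{w},
\[
\frac d{dt}\int_M\zeta b\,d\nu\le CpK\int_M\zeta\,d\nu+\int_M\zeta\,(pb\,\Delta_\psi w+b'\Delta_\psi f)\,e^{-f}\omega_\psi^n .
\]
Integration by parts with respect to $\omega_\psi$ turns the last integral into
\[
-\int_M\zeta\Big(b|X|_\psi^2+(2b'-b)\langle X,Y\rangle_\psi+(b''-b')|Y|_\psi^2\Big)d\nu .
\]
Insert $b'=2\lambda fb$ and $b''=(2\lambda+4\lambda^2f^2)b$ and complete the square. This gives \eqref{forward}.

Next we use the identity in \eqref{w} and integrate by parts with respect to $\omega_0$. As $\zeta/h=e^{(p-1)w-A\psi}$,
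\begin{align*}
\frac d{dt}\int_M\zeta\,d\nu
&=-\int_M\frac\zeta h\big\langle(p-1)X+p\nabla(G-A\psi),Y\big\rangle_0\,d\nu-pA\int_M\zeta f\,d\nu\\
&\ge-\int_M\zeta\Big((p-1)|X|_\psi|Y|_\psi+\frac{p|\nabla(G-A\psi)|_0}{\sqrt h}|Y|_\psi+Cp\Big)d\nu .
\end{align*}
Condition \eqref{range} implies $p-1\le b/(2\eps)$, because $4e<11$. Since $|X|_\psi\le|Z|_\psi+(2\lambda\eps+\frac12)|Y|_\psi$, we get
\begin{align*}
(p-1)|X|_\psi|Y|_\psi&\le b|Z|_\psi^2+b\Big(\frac1{16\eps^2}+\lambda+\frac1{4\eps}\Big)|Y|_\psi^2\\
&\le b|Z|_\psi^2+b\big(2\lambda-\tfrac14-\tfrac12\big)|Y|_\psi^2 .
\end{align*}
When we subtract \eqref{forward}, the positive term $\frac12\int\zeta b|Y|_\psi^2d\nu$ is therefore left over. As $b\ge c$, it absorbs the term containing $\nabla(G-A\psi)$, at the cost of $Cp^2\int\zeta h^{-1}(K+|\nabla\psi|_0^2)d\nu$. Together with $h\ge c$, this proves \eqref{backward}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
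Up to constants depending on $p$, both $J$ and $\int\zeta\,d\nu$ are comparable to $\|h\|_{L^p}^p$. The Gagliardo--Nirenberg and Calder\'on--Zygmund inequalities for $\omega_0$ give
\[
\|\nabla\psi\|_{L^{2p}}^2\le C_p\|\psi\|_\infty\|\psi\|_{W^{2,p}}\le C_p\|h\|_{L^p}.
\]
By H\"older's inequality, $\int h^{p-1}|\nabla\psi|_0^2\,d\nu\le C_p\|h\|_{L^p}^p$. Thus \eqref{backward} yields $J'\ge-C_pKJ$, and by Lemma \ref{smooth}
\[
J(0)\le C_pJ(1/K)\le C_pK^{(n-1)p}.
\]
This bounds $n+\Delta\varphi$ in $L^p$, and the Calder\'on--Zygmund inequality completes the proof.
\end{proof}

Taking $G=0$ and $\eps=L$ proves the $W^{2,1+\eta}$ estimate in Theorem \ref{main}(ii). For part (i), fix $r_*\le1$ smaller than the injectivity radius. For $r\le r_*$, let $G_r(x)$ be the average of $F$ against a smooth nonnegative kernel of mass one at scale $r$, supported in $B(x,r)$. Then
\begin{equation}\label{moll}
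\|G_r\|_\infty\le L,\qquad\|F-G_r\|_\infty\le\mu(r),\qquad\text{and we may take }K=Cr^{-2}.
\end{equation}
Given $p$, choose $\eps\le1$ with $p\le p(\eps)$, and then $r$ with $\mu(r)\le\eps$. Theorem \ref{quant} now gives Theorem \ref{main}(i).

\section{Estimate of the complex Hessian in $L^\infty$}

In this section we prove Theorem \ref{main}(iii), and constants may also depend on $I$. As in \cite{CC}, each step of a Moser iteration uses its own mollification of $F$. Put
\[
\kappa=\frac n{n-1},\qquad p_j=9n\kappa^j,\qquad\eps_j=\frac1{12p_j}\qquad(j\ge0).
\]
Then $p_j\le p(\eps_j)$ and $3n\le p(3\eps_0)$. Let $r_j$ be the largest $r\le r_*$ with $\mu(r)\le\eps_j$, and let $G^j=G_{r_j}$. If $r_j<r\le r_*$ then $\eps_j<\mu(r)$. Summing a geometric series, we find
\begin{equation}\label{dini}
\sum_j\eps_j\log\frac{r_*}{r_j}\le\int_0^{r_*}\sum_{j:\,\eps_j<\mu(r)}\eps_j\,\frac{dr}r\le nI .
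\end{equation}
In particular $r_0\ge c$. By Theorem \ref{quant}, the function $H=(n+\Delta\varphi)e^{-A\varphi}$ is bounded in $L^{p_0}$.

Fix $j\ge1$ and run \eqref{flow} with $G=G^j$, $\eps=\eps_j$ and $K=Cr_j^{-2}$. Write $p=p_j$, $q=p_{j-1}$ and $T=1/(p^2K)$. Note that $e^{w(0)}=H$ for every $j$.

The logarithmic density $f+G^j$ of $\omega_\psi$ differs from $G^0$ by at most $3\eps_0$. Theorem \ref{quant}, applied to $\psi(t)$ and $G^0$ with $L+1$ in place of $L$, bounds $\psi(t)$ in $W^{2,3n}$. Hence $|\nabla\psi|_0\le C$, independently of $j$. Now \eqref{backward} reads $J'\ge-Cp^2KJ$, so
\begin{equation}\label{step1}
\int_MH^p\,d\nu\le C\int_Me^{pw(t)}d\nu\qquad(0\le t\le T).
\end{equation}

Next use \eqref{forward} with the exponent $q$. Since $\eps\le1$, we have $(2\lambda\eps+\frac12)^2\le C\lambda$, and so $|X|_\psi^2\le C(|Z|_\psi^2+(2\lambda-\frac14)|Y|_\psi^2)$. Gronwall's lemma gives
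\[
\sup_{[0,T]}\int_Me^{qw}d\nu+\int_0^T\!\!\int_M|\nabla e^{qw/2}|_\psi^2\,d\nu\,dt\le C\int_MH^q\,d\nu .
\]
On $[T/2,T]$, Lemma \ref{smooth} gives $|\nabla\cdot|_0^2\le CT^{1-n}|\nabla\cdot|_\psi^2$. So at some time $t\in[T/2,T]$ the Sobolev inequality for $\omega_0$ yields
\[
\Big(\int_Me^{pw(t)}d\nu\Big)^{1/\kappa}\le CT^{-n}\int_MH^q\,d\nu .
\]
The measure $\nu$ is uniformly comparable to $\omega_0^n$. Combining the last inequality with \eqref{step1}, we obtain
\[
\|H\|_{L^{p_j}}\le\big(Cp_j^{2n}r_j^{-2n}\big)^{1/p_{j-1}}\|H\|_{L^{p_{j-1}}}.
\]
By \eqref{dini} the product of these factors is bounded. Thus $H\le C$, that is, $\omega_\varphi\le C\omega_0$. The lower bound follows from the equation. \qed

\section{Estimate of the potential in $C^{2/n+\eta}$}

Here $F$ is only assumed bounded, and $c,C$ again depend only on $(M,\omega_0)$ and $L$. We write $B_r$ for the ball of radius $r$ about $0$ in $\C^n$, and $\Delta_e=\sum_k\partial_k\partial_{\bar k}$. We identify real $(1,1)$-forms with Hermitian forms.

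A \emph{regularized maximum} of $u$ and $v$ is $\frac12(u+v)+\vartheta(u-v)$, where $\vartheta$ is smooth, even, convex, and equal to $|x|/2$ outside a small interval. Its Levi form dominates a convex combination of $dd^cu$ and $dd^cv$.

\subsection{Gaussian means}
We will use a standard fact of Morrey type. Let $0<a<2$, $a\ne1$. If $u$ is subharmonic, $|u|\le C$ on $B_2$, and
\begin{equation}\label{morrey}
\int_{B(x,r)}\Delta_eu\le Cr^{2n-2+a}\qquad(x\in B_1,\ r\le\tfrac12),
\end{equation}
then $u$ is bounded in $C^a(B_{1/2})$. Indeed, on $B_{3/4}$ the function $u$ is a Newtonian potential plus a bounded harmonic function. The part of the potential coming from distances comparable to $2^{-k}$ has $l$-th derivatives of size $O(2^{k(l-a)})$ for $l=0,1,2$, and one sums over $k$.

Fix finitely many charts, each identified with a neighborhood of $\overline B_4$, such that the balls $B_{1/2}$ cover $M$. In the $i$-th chart write $\omega_0=dd^c\rho_i$.

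Consider the flow \eqref{flow} with $G=0$. Test $\Delta_e(\varphi+\rho_i)$ against a cutoff at scale $r$, and write $\varphi=\psi(t)+(\varphi-\psi(t))$. By Lemma \ref{smooth}, the mass of $B(x,r)$ is at most $C(r^{2n}t^{1-n}+r^{2n-2}t)$. With $t=r^{2/n}$ this gives \eqref{morrey} for $a=2/n$. We recover in this way the case of \cite{HuZhou} that we need:
\[
\|\varphi\|_{C^\alpha}\le C,\qquad\text{where from now on}\quad\alpha=\frac3{2n},\quad\beta=2\alpha=\frac3n .
\]

Let $u_i$ be a regularized maximum of $\varphi+\rho_i$ and $C(|z|^2-6)$, with $C$ large. It equals $\varphi+\rho_i$ on $B_2$ and equals the quadratic function near $\partial B_4$, so it extends smoothly to $\C^n$. It is plurisubharmonic and uniformly $C^\alpha$ on bounded sets. By concavity of $\det^{1/n}$,
\begin{equation}\label{detlow}
\det(dd^cu_i)\ge c\quad\text{on }\C^n .
\end{equation}

Let $g$ be a standard complex Gaussian vector in $\C^n$, with $\E|g_k|^2=1$. For $s\in\R$ define
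\[
W_i(x,s)=\E\,u_i(x+e^sg),\qquad N_i(x,s)=W_i(x,s)-u_i(x).
\]
We omit the index $i$ when a single chart is involved, and the subscript $s$ denotes a derivative. By rotation invariance, $W(x,\operatorname{Re}\sigma)=\E\,u(x+e^\sigma g)$ is plurisubharmonic in $(x,\sigma)\in\C^n\times\C$. In particular $N$ is positive, convex and increasing in $s$. For $x\in\overline B_1$ we have
\begin{equation}\label{basic}
\begin{gathered}
2e^{2s}\Delta_eW=W_s\le N(x,s+1),\qquad N\le C(e^{\alpha s}+e^{2s}),\\
|\nabla_xW|\le Ce^{(\alpha-1)s}\quad\text{if }s\le0 .
\end{gathered}
\end{equation}
These follow from the heat equation, convexity, and the H\"older bound. We also need a version of $N$ whose growth in $s$ is under control. Put
\[
\mathcal E(s)=e^{\beta s}+e^{2s},\qquad\widetilde N_i(x,s)=\int_0^\infty4e^{-4r}N_i(x,s+r)\,dr+\mathcal E(s).
\]
The integral, call it $N'$, satisfies $N'_s=4(N'-N)$, hence $N'_{ss}\le4N'_s$. Therefore
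\begin{equation}\label{doubling}
N\le\widetilde N,\qquad0<\widetilde N_{ss}\le4\widetilde N_s .
\end{equation}

\begin{lem}\label{charts}
There is a constant $C_0$ such that, if a point $x$ lies in $\overline B_1$ in both the $i$-th and the $j$-th chart, then for all $s\in\R$
\[
N_i(x,s)\le N_j(x,s+C_0)+C_0\mathcal E(s),\qquad\widetilde N_i(x,s)\le\widetilde N_j(x,s+C_0).
\]
\end{lem}

\begin{proof}
The first inequality is clear from \eqref{basic} for $s\ge0$, so let $s\le0$. Let $\Psi$ be the change of coordinates. On a ball of uniform radius $r_0$ about $x$, the function $u_i-u_j\circ\Psi$ is pluriharmonic. So $u_i(x+e^sg)-u_i(x)$ and $u_j(\Psi(x+e^sg))-u_j(\Psi(x))$ have the same integral over the event $|e^sg|<r_0$.

Replacing $\Psi(x+e^sg)$ by $\Psi(x)+e^s\Psi'(x)g$ costs at most $Ce^{2\alpha s}$, by the H\"older bound. The complementary event contributes $O(e^{2s})$. Thus
\[
N_i(x,s)\le\E\,u_j\big(\Psi(x)+e^s\Psi'(x)g\big)-u_j(\Psi(x))+C\mathcal E(s).
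\]
If $e^{C_0}\ge\|\Psi'(x)\|$, then $e^{C_0}g$ has the law of $\Psi'(x)g+g'$, where $g'$ is an independent complex Gaussian vector invariant under $g'\mapsto e^{\sqrt{-1}\theta}g'$. Averaging over $g'$ increases a plurisubharmonic function. This proves the first inequality.

Integrating it against $4e^{-4r}dr$ gives the second, after enlarging $C_0$, because a fixed multiple of $\mathcal E(s)$ is bounded by a fixed translate of $\mathcal E$.
\end{proof}

Fix a smooth $\chi:\overline B_1\to[-1,0]$ with $\chi=0$ on $B_{1/2}$ and $\chi=-1$ on $\partial B_1$. Let $A_0=C_0+2$, and choose $A_1\ge1$ so that $A_1\omega_0+A_0dd^c\chi\ge0$ in every chart. On the $i$-th copy of $\overline B_1$ put $v_i=A_0\chi-A_1\varphi$. Then, for some constant $C_1$,
\begin{equation}\label{v}
|v_i|\le C_1,\qquad dd^cv_i\ge-A_1\omega_\varphi .
\end{equation}

\subsection{Two transforms}
The first transform supplies $n-1$ eigenvalues of our barrier. For $\tau\in\R$ and $x\in\overline B_1$ define
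\[
D_i(x,\tau)=\min_{s\in\R}\big(e^{-\tau}\widetilde N_i(x,s)-s\big).
\]
The minimum is attained at the unique $s_\tau(x)$ with $\widetilde N_s=e^\tau$. The function $D$ is smooth and decreasing in $\tau$. From $\widetilde N\ge e^{2s}$, \eqref{basic} and Lemma \ref{charts} we get
\begin{equation}\label{D}
s_\tau\ge-D,\qquad-\tfrac\tau2\le D\le C(1+|\tau|),\qquad D_i\le D_j+C_0 ,
\end{equation}
the last inequality holding on the overlap of the closed unit balls.

For a Hermitian form $S\ge0$ on $\C^n$, let
\[
\mm(S)=\min_P\det(S|_P)^{1/(n-1)},
\]
where $P$ ranges over complex hyperplanes. By Minkowski's determinant inequality, $\mm$ is homogeneous of degree one and superadditive. For $S'\ge0$, diagonalizing $S'$ and expanding in principal minors of $S$ gives
\begin{equation}\label{det}
\det(S+S')\ge\mm(S)^{n-1}\tr S' .
\end{equation}
The following is a quantitative form of Kiselman's minimum principle.

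\begin{lem}\label{kis}
The function $\Phi_\tau=u+e^\tau D(\cdot,\tau)$ is plurisubharmonic on $B_1$, and
\[
\mm(dd^c\Phi_\tau)^{n-1}\ge c\,e^{-2D(\cdot,\tau)-\tau}.
\]
\end{lem}

\begin{proof}
Let $\xi=e^rg$, where $r$ is independent of $g$ and has density $4e^{-4r}$ on $(0,\infty)$. Then $U=u+\widetilde N$ satisfies
\[
U(x,\operatorname{Re}\sigma)=\E\,u(x+e^\sigma\xi)+\mathcal E(\operatorname{Re}\sigma).
\]
Let $\mathcal H$ be the Levi form of this function at $(x,s)$, where $s=s_\tau(x)$, and let $\mathcal L_y$ be the Levi form of $u$ at $y$. For $(e,a)\in\C^n\times\C$,
\[
\mathcal H(e,a)\ge\E\,\mathcal L_{x+e^s\xi}(e+ae^s\xi),\qquad\mathcal H(0,1)=\tfrac14\widetilde N_{ss}\le e^\tau,
\]
where we used \eqref{doubling}. Since $\Phi_\tau=\min_s(U-e^\tau s)$, its Levi form is $S_{k\bar l}=U_{k\bar l}-U_{ks}U_{s\bar l}/U_{ss}$. This is the Schur complement of $\mathcal H(0,1)$ in $\mathcal H$. Hence $S\ge0$, and for every hyperplane $P$
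\[
\det(\mathcal H|_{P\oplus\C})=\det(S|_P)\,\mathcal H(0,1).
\]
Let $e_0$ be a unit normal to $P$. The map $(e,a)\mapsto e+ae^s\xi$ from $P\oplus\C$ to $\C^n$ has determinant of modulus $e^s|\langle\xi,e_0\rangle|$. By Minkowski's inequality and \eqref{detlow},
\[
\det(\mathcal H|_{P\oplus\C})^{1/n}\ge c\,e^{2s/n}\,\E|\langle\xi,e_0\rangle|^{2/n}\ge c\,e^{2s/n}.
\]
Thus $\det(S|_P)\ge ce^{2s-\tau}$, and $s\ge-D$ by \eqref{D}.
\end{proof}

The second transform supplies one large eigenvalue. For $\Lambda>0$ and $x\in\overline B_1$ put
\begin{gather*}
\Theta_i(x,s)=s+A_1N_i(x,s)-v_i(x)=s+A_1(W_i-\rho_i)-A_0\chi,\\
R_i(x)=\sup_{s\in\R}\big(N_i(x,s)-\Lambda e^{2\Theta_i(x,s)}\big).
\end{gather*}

\begin{lem}\label{R}
There is a constant $\Lambda_0$ such that for $\Lambda\ge\Lambda_0$ the function $R_i$ is continuous and nonnegative, and has the following properties.
\begin{enumerate}[(a)]
\item $N_i(x,s)\le R_i(x)+C\Lambda e^{2s}$ for all $s$.
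\item If $x\in\partial B_1$ in the $i$-th chart and $x\in B_{1/2}$ in the $j$-th chart, then $R_i(x)\le R_j(x)+C\Lambda^{-\beta/(2-\beta)}$.
\item If $x_0\in B_1$ and $R_i(x_0)>0$, there is a smooth function $V$ near $x_0$ such that $V-u_i\le R_i$, with equality at $x_0$, and
\[
dd^cV(x_0)\ge0,\qquad\Delta_eV(x_0)\ge c\Lambda .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The expression $N-\Lambda e^{2\Theta}$ tends to $0$ uniformly as $s\to-\infty$. Since $\Theta\ge s-C_1$, \eqref{basic} shows that for large $\Lambda$ it can be positive only where
\begin{equation}\label{small}
e^{(2-\alpha)s}\le C/\Lambda .
\end{equation}
So $R$ is continuous and nonnegative, and the supremum is attained when it is positive. By enlarging $\Lambda_0$, we can make every $s$ satisfying \eqref{small} as negative as we wish.

(a) If $A_1N\le1$, then $\Theta\le s+C$ and the claim follows from the definition of $R$. Otherwise $s\ge-C$ by \eqref{basic}, and then $N\le Ce^{2s}$.

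(b) It suffices to consider $s$ satisfying \eqref{small}. Then $s\le0$ and $A_1N_j(x,s+C_0)\le1$. Since $v_j(x)-v_i(x)=C_0+2$, we have $\Theta_j(x,s+C_0)\le\Theta_i(x,s)-1$. By Lemma \ref{charts},
\[
N_i(x,s)-\Lambda e^{2\Theta_i(x,s)}\le R_j(x)+2C_0e^{\beta s}-c\Lambda e^{2s}.
\]
Maximizing the last two terms over $s$ gives (b).

(c) Let the supremum at $x_0$ be attained at $s_0$. By \eqref{small} and \eqref{basic} we may assume $A_1W_s\le1$ at $(x_0,s_0)$. The first and second derivative tests in $s$ give
\[
W_s=2\Lambda e^{2\Theta}(1+A_1W_s),\qquad W_{ss}\le\Lambda e^{2\Theta}\big(4(1+A_1W_s)^2+2A_1W_{ss}\big).
\]
Eliminating $\Lambda e^{2\Theta}$ from the second relation, we obtain
\begin{equation}\label{tests}
W_s\ge c\Lambda e^{2s_0},\qquad W_{ss}\le2W_s(1+A_1W_s)^2\le8W_s .
\end{equation}

As $\Theta_s\ge1$, the equation $\Theta(x,s(x))=\Theta(x_0,s_0)$ defines a smooth function $s(x)$ near $x_0$. By \eqref{basic}, $|\nabla s(x_0)|\le Ce^{(\alpha-1)s_0}$. Set
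\[
V(x)=W(x,s(x))-\Lambda e^{2\Theta(x_0,s_0)}.
\]
Then $V-u\le R$, with equality at $x_0$. Let $\mathcal H\ge0$ now denote the Levi form of $W(x,\operatorname{Re}\sigma)$ at $(x_0,s_0)$, and put $\mathcal P(e)=\mathcal H(e,2\partial s(e))$. The chain rule and the equation defining $s(x)$ give, at $x_0$,
\[
dd^cV=\mathcal P+W_s\,dd^cs,\qquad dd^cs=-A_1dd^cV+A_1\omega_0+A_0dd^c\chi\ge-A_1dd^cV .
\]
Hence $(1+A_1W_s)\,dd^cV\ge\mathcal P\ge0$. Finally, $\mathcal H(e,a)\ge\frac12\mathcal H(e,0)-\mathcal H(0,a)$. So \eqref{basic} and \eqref{tests} yield
\[
\tr\mathcal P\ge\tfrac12\Delta_eW-W_{ss}|\partial s|^2\ge W_se^{-2s_0}\big(\tfrac14-Ce^{2\alpha s_0}\big)\ge c\Lambda
\]
once $\Lambda_0$ is large. Since $1+A_1W_s\le2$, this proves (c).
\end{proof}

\subsection{Averaging over scales}
Let $0<\eps\le\frac14$, to be fixed below, and put $\gamma=\frac n2-\eps$. Note that $\gamma>\frac n3=1/\beta$. \emph{The constants $c$, $C$, $C_k$ and $\Lambda_0$ do not depend on $\eps$.} Define
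\[
\overline D_i(x,\tau)=\int_0^\infty\eps e^{-\eps r}D_i(x,\tau+r)\,dr,\qquad\text{so that}\quad\partial_\tau\overline D=\eps(\overline D-D).
\]
For a fixed smooth $\varphi$, the first two $x$-derivatives of $D$ stay bounded as $\tau\to+\infty$, so we may differentiate under the integral. On $B_1$ we have $dd^cD(\cdot,\tau)=e^{-\tau}(dd^c\Phi_\tau-\omega_\varphi)$. Therefore
\begin{equation}\label{Dbar}
dd^c\overline D\ge\eps e^{-\tau}(S-\omega_\varphi),\qquad S:=\int_0^\infty e^{-(1+\eps)r}dd^c\Phi_{\tau+r}\,dr .
\end{equation}
By superadditivity of $\mm$ and Lemma \ref{kis},
\[
\mm(S)\ge\frac c\eps\int_0^\infty\eps e^{-\eps r}\exp\Big(-\frac{2D(x,\tau+r)+\tau+nr}{n-1}\Big)dr .
\]
Jensen's inequality for the probability measure $\eps e^{-\eps r}dr$ now gives the gain we are after:
\begin{equation}\label{gain}
\mm(S)^{n-1}\ge c\,\eps^{1-n}\exp\big(-2\overline D-\tau-n/\eps\big).
\end{equation}

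\begin{prop}\label{key}
If $\eps$ is small enough, depending only on $(M,\omega_0)$ and $L$, then $\overline D_i(x,\tau)\le C_\eps-\gamma\tau$ for all $i$, all $x\in\overline B_1$ and all $\tau\le\tau_1:=\log(\eps/A_1)$.
\end{prop}

\begin{proof}
Let
\[
\mathcal Y(\tau)=\max_i\max_{x\in\overline B_1}\big(\overline D_i(x,\tau)+v_i(x)\big).
\]
Since $\varphi$ is smooth, $N\le C_\varphi e^{2s}$. Testing with $s=\tau/\beta$ gives $\overline D\le D\le C_\varphi-\tau/\beta$ for $\tau\le0$. As $\gamma>1/\beta$, the function $\mathcal Y(\tau)+\gamma\tau$ attains a maximum $\mathcal M$ on $(-\infty,\tau_1]$.

If it does so at $\tau_1$, then $\mathcal M\le C_\eps$ by \eqref{D}, and we are done. So suppose that the maximum is attained at some $\tau<\tau_1$, with chart $i_0$ and point $x_0$. We show that $\mathcal M$ cannot exceed a uniform constant.

\emph{Step 1: choice of $\Lambda$.} Put $\mathcal B=\mathcal Y(\tau)+\gamma/\eps$. At the maximum, $\partial_\tau\overline D_{i_0}=-\gamma$, which says that $D_{i_0}=\overline D_{i_0}+\gamma/\eps$. By \eqref{v},
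\begin{equation}\label{B}
D_{i_0}(x_0,\tau)\ge\mathcal B-C_1,\qquad\overline D_i(x,\tau)\le\mathcal B-\gamma/\eps+C_1\quad\text{for all }i,x .
\end{equation}
Let $\Gamma$ be a constant independent of $\eps$, chosen in Step 2, and set
\[
s_*=\Gamma-\mathcal B,\qquad\Lambda=e^{\tau-2s_*}.
\]
We have $s_*\le\tau/\beta+\Gamma-\mathcal M$, and hence $\Lambda\ge e^{(1-2/\beta)\tau}e^{2(\mathcal M-\Gamma)}$. So if $\mathcal M$ exceeds a uniform constant, as we now assume, then $\Lambda\ge\Lambda_0$, $\mathcal E(s_*)\le2e^\tau$, and the error term in Lemma \ref{R}(b) is at most $e^\tau$.

\emph{Step 2: $R_{i_0}(x_0)>0$.} Integrating Lemma \ref{R}(a) against $4e^{-4r}dr$ gives
\[
\widetilde N_{i_0}(x_0,s_*)\le R_{i_0}(x_0)+C_2e^\tau ,
\]
with $C_2$ independent of $\Gamma$. Testing the definition of $D$ with $s_*$ and using \eqref{B},
\[
\mathcal B-C_1\le e^{-\tau}R_{i_0}(x_0)+C_2+\mathcal B-\Gamma .
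\]
We fix $\Gamma=C_1+C_2+1$. Then $R_{i_0}(x_0)>0$.

\emph{Step 3: the maximum principle.} Let $(i,x)$ maximize
\[
Q_i(x)=\overline D_i(x,\tau)+v_i(x)+\eps e^{-\tau}R_i(x)
\]
over all charts and all $x\in\overline B_1$. By Step 2 the maximum exceeds $\mathcal Y(\tau)$, so $R_i(x)>0$. Moreover $x\notin\partial B_1$. Otherwise, in a chart $j$ with $x\in B_{1/2}$, \eqref{D} and Lemma \ref{R}(b) would give
\[
Q_j(x)-Q_i(x)\ge-C_0+A_0-\eps>0 .
\]

Let $V$ be the function from Lemma \ref{R}(c) at $x$. Then $\overline D_i+v_i+\eps e^{-\tau}(V-u_i)$ has a local maximum at $x$. Using \eqref{Dbar}, \eqref{v} and $A_1\le\eps e^{-\tau}$, we find
\[
3\,\omega_\varphi\ge S+dd^cV\quad\text{at }x .
\]
Take determinants. The equation \eqref{MA}, together with \eqref{det}, \eqref{gain} and \eqref{B}, gives
\begin{align*}
C&\ge c\,\Lambda\,\eps^{1-n}\exp\big(-2\overline D_i(x,\tau)-\tau-n/\eps\big)\\
&\ge c\,\eps^{1-n}\exp\big(-2\Gamma-2C_1+(2\gamma-n)/\eps\big)=c\,\eps^{1-n}e^{-2\Gamma-2C_1-2}.
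\end{align*}
Since $n\ge2$, this is false when $\eps$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Fix $\eps$ as in Proposition \ref{key}; constants may now depend on it. Choose $\theta\in(0,1)$ so small that $\gamma'=\gamma/(1-\theta)<n/2$. The function $D$ is decreasing in $\tau$ and $D\ge-\tau/2$. So for $\tau\le\tau_1$,
\[
C-\gamma\tau\ge\overline D(x,\tau)\ge\big(1-e^{-\eps\theta|\tau|}\big)D(x,(1-\theta)\tau)-\frac1{2\eps}.
\]
Together with \eqref{D}, this gives $D(x,\tau)\le C-\gamma'\tau$ for all $\tau\le0$, and thus $s_\tau\ge\gamma'\tau-C$. Recall that $\widetilde N_s(x,s_\tau)=e^\tau$ and that $\widetilde N$ is convex. It follows that $\widetilde N_s(x,s)\le Ce^{s/\gamma'}$ for $s\le-C$. Integrating from $-\infty$, and using \eqref{basic} for the remaining range, we get
\[
N(x,s)\le Ce^{s/\gamma'}\qquad(s\le1).
\]
By \eqref{basic},
\[
\int_{B(x,e^s)}\Delta_eu\le Ce^{2ns}\Delta_eW(x,s)\le Ce^{(2n-2+1/\gamma')s}\qquad(s\le0).
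\]
This is \eqref{morrey} with the exponent $1/\gamma'>2/n$. Hence $\varphi$ is bounded in $C^a$ for some $a>2/n$.

For $n\ge3$ we may assume $a<1$. Let $\mathbf M$ be the Hardy--Littlewood maximal function of $|\nabla^2\varphi|$. Comparing $\nabla\varphi(x)$ with a smooth average at scale $r\le r_*$ gives $|\nabla\varphi|\le C(r\mathbf M+r^{a-1})$. Optimizing in $r$,
\[
|\nabla\varphi|\le C(1+\mathbf M)^{\frac{1-a}{2-a}}.
\]
By Section 2, $\mathbf M$ is bounded in $L^p$ for some $p>1$. So $\nabla\varphi$ is bounded in $L^q$ with
\[
q=p\,\frac{2-a}{1-a}>\frac{2-2/n}{1-2/n}=\frac{2(n-1)}{n-2}.
\]
Taking $\eta$ small enough for all three estimates completes the proof.
\end{proof}

\section{Sharpness of the exponents}

We construct a potential on the unit ball $B\subset\C^n$ that contains many rescaled copies of $|z|^2$, and then insert it into each copy. The rescalings preserve the Monge-Amp\`ere density. For small $t>0$ put
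\[
\delta=8^{n-1}t^{n/2},\qquad T=\operatorname{diag}\big(\delta,\tfrac18,\dots,\tfrac18\big),\qquad\text{so that}\quad|\det T|^2=t^n .
\]

\begin{lem}\label{block}
There is $c_0=c_0(n)>0$ with the following property. For all small $t$ there are a function $v\in C_c^\infty(B)$ and $m=\lfloor c_0/t\rfloor$ disjoint ellipsoids $a_j+T\overline B\subset B$ such that $u=|z|^2+v$ is strictly plurisubharmonic, and each $u(a_j+T\zeta)-t|\zeta|^2$ is pluriharmonic for $\zeta\in B$.
\end{lem}

\begin{proof}
Fix a smooth radial subharmonic function $\ell$ on $\C$ that equals $|y|^2$ for $|y|\le1$ and $c_1\log|y|+c_2$ for $|y|\ge2$. Let $y_j=j/(8m)$ for $1\le j\le m$. Since $\delta\le8^{n-1}t$, these points are at least $3\delta$ apart if $c_0$ is small. Define
\[
\phi(y)=t|y|^2+t(1-\delta^2)\sum_{j=1}^m\Big(\ell\Big(\frac{y-y_j}\delta\Big)+c_1\log\delta\Big).
\]
This function is strictly subharmonic. On the disc $|y-y_j|<\delta$ it equals $t\delta^{-2}|y-y_j|^2$ plus a harmonic function.

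The $j$-th summand is $c_1\log(\delta+|y-y_j|)+O(1)$. The $k$-th nearest of the points $y_j$ to $y$ is at distance at least $(k-1)/(16m)$. So for $|y|\le1$,
\[
|\phi(y)|\le Ct(m+|\log\delta|)\le C(c_0+t|\log t|).
\]
Write $z=(z_1,z')$. If first $c_0$ and then $t$ are small, the function
\[
u'(z)=\tfrac14+\phi(z_1)+64t|z'|^2
\]
takes values in $[\frac3{16},\frac5{16}]$ on $B$. Let $u$ be a regularized maximum of $u'$ and $|z|^2$ which equals $u'$ for $|z|\le\frac14$ and equals $|z|^2$ for $|z|^2\ge\frac12$. The ellipsoids with centers $a_j=(y_j,0)$ lie in $\{|z|\le\frac14\}$ and have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Extend $v$ by zero, and define $v_k\in C_c^\infty(B)$ by
\[
v_0=0,\qquad v_{k+1}(z)=v(z)+t\sum_{j=1}^mv_k\big(T^{-1}(z-a_j)\big).
\]
Let $u_k=|z|^2+v_k$. Outside the ellipsoids, $u_{k+1}=u$. Inside them, $u_{k+1}(a_j+T\zeta)-tu_k(\zeta)$ is pluriharmonic. Because $|\det T|^2=t^n$, induction shows that $u_k$ is strictly plurisubharmonic and that every value of $\det(dd^cu_k)$ is a value of $\det(dd^cu)$ on $\overline B$. So $\log\det(dd^cu_k)$ is bounded independently of $k$.

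Induction also gives $m^k$ disjoint ellipsoids $x+T^kB$ on which
\[
u_k(x+T^k\zeta)=t^k|\zeta|^2+\text{a pluriharmonic function of }\zeta .
\]
Their total volume is $(mt^n)^k|B|\ge(ct^{n-1})^k|B|$. Here and below $c>0$ depends only on $n,p,a,q$. We draw three consequences.

First, $\Delta_eu_k\ge(t\delta^{-2})^k$ on these ellipsoids, so
\[
\int_B(\Delta_eu_k)^p\ge c\,\big(c\,t^{(n-1)(1-p)}\big)^k .
\]

Second, the mean of $u_k$ over the circle of radius $\delta^k$ about $x$ in the $z_1$ direction exceeds $u_k(x)$ by $t^k$. Hence
\[
\|u_k\|_{C^a}\ge c\,(t\delta^{-a})^k\ge c\,\big(c\,t^{1-na/2}\big)^k .
\]

Third, on each ellipsoid $\partial_{z_1}u_k=(t/\delta)^k(\bar\zeta_1+\Xi(\zeta))$ with $\Xi$ holomorphic. Since $\int_B(\bar\zeta_1+\Xi)\zeta_1=\int_B|\zeta_1|^2$, H\"older's inequality gives $\int_B|\bar\zeta_1+\Xi|^q\ge c$. Therefore
\[
\int_B|\nabla u_k|^q\ge c\,\big(c\,t^{\,n-1-q(n-2)/2}\big)^k .
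\]

Under the hypotheses of the theorem the exponents of $t$ in these bounds are negative, the third being used only for $n\ge3$. Fix $t$ so small that the quantities raised to the power $k$ exceed $1$.

It remains to place the example in $M$. Near a point choose coordinates $y$ in which $\omega_0=dd^c(|y|^2+\rho)$ with $\rho=O(|y|^3)$. Let $\varphi_*$ be $-\rho$ times a cutoff at scale $r$ which equals $1$ for $|y|\le r$. Then $dd^c\varphi_*=O(r)$. So for small $r$ the form $\omega_{\varphi_*}$ is K\"ahler, and it equals $r^2dd^c|z|^2$ on the unit ball of the coordinates $z=y/r$. The potentials $\varphi_k=\varphi_*+r^2v_k$, normalized by adding constants, solve \eqref{MA} with uniformly bounded $F_k$, and their norms diverge as claimed.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ca1} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.

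\bibitem{Ca2} L. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. 44 (1991), 965--969.

\bibitem{Cao} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985), 359--372.

\bibitem{CC} X. Chen and J. Cheng, \emph{Gradient estimate for complex Monge-Ampere equation with continuous right hand side}, arXiv:2201.13330.

\bibitem{CH} X. Chen and W. He, \emph{The complex Monge-Amp\`ere equation on compact K\"ahler manifolds}, arXiv:1004.0543.

\bibitem{CX} J. Cheng and Y. Xu, \emph{Interior $W^{2,p}$ estimate for small perturbations to the complex Monge-Amp\`ere equation}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{De} J.-P. Demailly, \emph{Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection}, Aspects Math. E26, Vieweg, 1994, 105--126.

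\bibitem{DDGHKZ} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej and A. Zeriahi, \emph{H\"older continuous solutions to Monge-Amp\`ere equations}, J. Eur. Math. Soc. 16 (2014), 619--647.

\bibitem{DFS} G. De Philippis, A. Figalli and O. Savin, \emph{A note on interior $W^{2,1+\eps}$ estimates for the Monge-Amp\`ere equation}, Math. Ann. 357 (2013), 11--22.

\bibitem{He} W. He, \emph{On the regularity of the complex Monge-Amp\`ere equations}, Proc. Amer. Math. Soc. 140 (2012), 1719--1727.

\bibitem{HuZhou} Y. Hu and B. Zhou, \emph{H\"older estimates for complex Monge-Amp\`ere equations with $L^p$ densities on K\"ahler manifolds}, arXiv:2612.17031.

\bibitem{HuangZhang} L. Huang and X. Zhang, \emph{The Dirichlet problem for complex Monge-Amp\`ere equations with H\"older continuous right-hand sides}, arXiv:2611.11173.

\bibitem{JLZ} X. Jin, J. Liu and X. Zhang, \emph{Global $C^{2,\alpha}$ estimates for complex $k$-Hessian equations on compact Hermitian manifolds}, arXiv:2612.15060.

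\bibitem{Ki} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978), 137--148.

\bibitem{Ko} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998), 69--117.

\bibitem{Ko2} S. Ko\l odziej, \emph{The Monge-Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. 52 (2003), 667--686.

\bibitem{LWZ} H. Li, B. Wang and K. Zheng, \emph{Global $C^{2,\alpha}$ estimate for complex Monge-Amp\`ere equations on compact K\"ahler manifolds}, arXiv:2610.14870.

\bibitem{Sch} T. Schmidt, \emph{$W^{2,1+\eps}$ estimates for the Monge-Amp\`ere equation}, Adv. Math. 240 (2013), 672--689.

\bibitem{XJW} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge-Amp\`ere equations}, Proc. Amer. Math. Soc. 123 (1995), 841--845.

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

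\end{thebibliography}

\end{document}
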